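\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Optimal Regularisation of Eigenvector Overlaps\\ of non-Hermitian Random Matrices}
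\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diagonal eigenvector overlaps of an $N\times N$ matrix with i.i.d.\ entries are of order $N$ in the bulk. We determine, up to a power of $\log(1/\delta)$, how small they can be made by a perturbation of norm $\delta\geq N^{-1/30}$. The answer is independent of $N$: it is $\delta^{-1}$ in the bulk and $\delta^{-2/3}$ at the edge. No perturbation takes any overlap below this level, and one perturbation takes the entire overlap matrix down to it. The same law holds for band and sparse matrices. For an arbitrary matrix of norm one we obtain the dimension-free bound $C\delta^{-2}$, which is optimal up to the constant.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Suppose that an $N\times N$ matrix $B$ has distinct eigenvalues $z_n$, with right and left eigenvectors normalised by $\mbf l_n^*\mbf r_m=\delta_{nm}$. Its overlap matrix
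\begin{align*}
O_{nm}:=\mbf l_n^*\mbf l_m\,\mbf r_m^*\mbf r_n
\end{align*}
is the Gram matrix of the spectral projections $\mbf r_n\mbf l_n^*$. The eigenvalues of $B+\zeta Y$ have derivatives $\mbf l_n^*Y\mbf r_n$ at $\zeta=0$. Thus $\sqrt{O_{nn}}$ is the condition number of $z_n$, and $\|O\|^{1/2}$ is the condition number of the whole vector of eigenvalues when $Y$ is measured in the Frobenius norm.

The eigenvalues of random matrices are badly conditioned. Chalker and Mehlig \cite{CM} found that for the complex Ginibre ensemble the mean of $O_{nn}$ is asymptotically $N(1-|z_n|^2)$, and Bourgade--Dubach \cite{BD} and Fyodorov \cite{F} computed the limiting distribution. For general i.i.d.\ matrices, Cipolloni--Erd\H os--Henheik--Schr\"oder \cite{CEHS} proved that $O_{nn}\geq N^{1-\xi}$ throughout the bulk. Osman \cite{O} showed that the laws of $O_{nn}/N$ in the bulk and of $O_{nn}/N^{1/2}$ at the edge are universal, for complex matrices and for real eigenvalues of real matrices. Complex eigenvalues of real matrices are the subject of \cite{R}.

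As recalled in \cite{O}, much of the interest in upper bounds on overlaps comes from a problem going back to Davies \cite{D}: given a matrix $A$ and $\delta>0$, how well conditioned can one make $A+E$ with $\|E\|\leq\delta$? Banks--Kulkarni--Mukherjee--Srivastava \cite{BKMS} showed that if $G$ is a complex Ginibre matrix, then the overlaps of $A+\delta G$ satisfy
\begin{align}
\mbb E\sum_{z_n\in U}O_{nn}\leq\frac{N^2|U|}{\pi\delta^2}\label{eq:BKMS}
\end{align}
for open sets $U$. Estimates of this kind underlie the fast diagonalisation algorithm of \cite{BGKS}. Real and non-Gaussian noise was treated by Jain--Sah--Sawhney \cite{JSS} and Erd\H os--Ji \cite{EJ}, and Colbrook \cite{C} constructed deterministic perturbations with bounds polynomial in $N/\delta$.

All these bounds grow with $N$. In \eqref{eq:BKMS} this cannot be avoided, since independent noise creates overlaps of order $N$ by itself. For instance, if $A$ is a Ginibre matrix then so is $A+\delta G$, up to scaling. We show that a perturbation adapted to $A$ removes the dependence on $N$ altogether, and we find the optimal dependence on $\delta$, both for random matrices and in the worst case.

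\subsection{Main Results}
\paragraph{Notation} We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Frobenius norms, $|A|^2=A^*A$ and $A_z=A-z$. Inequalities between Hermitian matrices refer to the positive semidefinite order. The open disc with centre $z$ and radius $r$ is $D(z,r)$. The letters $C,c$ stand for positive absolute constants, $x\lesssim y$ means $x\leq Cy$, and $x\simeq y$ means $x\lesssim y\lesssim x$. An event has very high probability if, for every $D>0$, it fails with probability at most $N^{-D}$ once $N$ is large enough.

\begin{definition}\label{def:X}
Fix $\epsilon>0$ and constants $C_p$, and let $N^\epsilon\leq M\leq N$. We call $X=(x_{jk})_{j,k=1}^N$ a \textbf{generalised non-Hermitian Wigner matrix} if its entries are independent, centred, real or complex random variables with
\begin{align*}
\sum_j\mbb E|x_{jk}|^2=\sum_k\mbb E|x_{jk}|^2=1,\qquad\mbb E|x_{jk}|^p\leq C_pM^{-p/2}\quad(p\geq2).
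\end{align*}
\end{definition}

The matrices of \cite{O} correspond to $M=N$. The definition also covers band matrices of bandwidth $M$ and sparse matrices with about $M$ non-zero entries per row. For $0<\delta\leq1$ we set
\begin{align}
\varrho_\delta(z):=\left((1-|z|^2)^2+\delta^{4/3}\right)^{1/4},\qquad L:=\log(e/\delta).\label{eq:rho}
\end{align}
Our main result identifies $\varrho_\delta(z)/\delta$ as the size of the overlaps after optimal regularisation.

\begin{theorem}\label{thm1}
Let $X$ be a generalised non-Hermitian Wigner matrix and $M^{-1/30}\leq\delta\leq1$. With very high probability the following statements hold.
\begin{enumerate}[i)]
\item For every $E$ with $\|E\|\leq\delta$, every simple eigenvalue $z_n$ of $X+E$ satisfies
\begin{align}
O_{nn}\gtrsim\frac{\varrho_\delta(z_n)}{\delta}.\label{eq:lower}
\end{align}
\item There is a complex matrix $E$ with $\|E\|\leq\delta$ such that $B=X+E$ has distinct eigenvalues,
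\begin{align}
O\leq CL^6\diag\left(\frac{\varrho_\delta(z_n)}{\delta}\right)_{n=1}^N,\label{eq:upper}
\end{align}
and, for all $z\notin\spec B$,
\begin{align}
\|(B-z)^{-1}\|\lesssim\frac{L^3\delta^{-1/2}}{\dist(z,\spec B)}.\label{eq:res}
\end{align}
\end{enumerate}
\end{theorem}

In both parts $E$ may depend on $X$. For fixed $\delta$, the overlaps of $B$ are bounded as $N\to\infty$, and by \eqref{eq:res} so is its constant in the Bauer--Fike inequality. In particular we obtain the optimal exponent for both the mean and the largest overlap.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm1}, with probability tending to one,
\begin{align*}
\frac1\delta\lesssim\inf_{E}\frac1N\sum_{n=1}^NO_{nn}\leq\inf_E\max_nO_{nn}\leq\inf_E\|O\|\lesssim\frac{L^6}{\delta},
\end{align*}
where the infima run over all $\|E\|\leq\delta$ for which $X+E$ has distinct eigenvalues.
\end{corollary}

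It is instructive to compare with the unperturbed scaling. If $\delta$ is formally set equal to the spacing $1/(N\varrho_\delta(z))$ of the small singular values of $X-z$, then $\varrho_\delta(z)/\delta$ becomes $N(1-|z|^2)$ in the bulk and $N^{1/2}$ at the edge. These are the two normalisations in \cite{O}.

The perturbation in Theorem \ref{thm1} comes from a deterministic construction, which also settles the worst case.

\begin{theorem}\label{thm2}
\begin{enumerate}[i)]
\item For every $N\times N$ matrix $A$ with $\|A\|\leq1$ and every $0<\delta\leq1$, there is a complex matrix $B$ with distinct eigenvalues such that $\|B-A\|\leq\delta$,
\begin{align*}
\|O\|\lesssim\delta^{-2},\qquad\text{and}\qquad\|(B-z)^{-1}\|\lesssim\frac{\delta^{-1}}{\dist(z,\spec B)}\quad(z\notin\spec B).
\end{align*}
\item If $\delta\leq1/440$ and $N\geq\log_2(1/\delta)$, there is an $A$ with $\|A\|\leq1$ such that every $B$ with $\|B-A\|\leq\delta$ has a simple eigenvalue with $O_{nn}\gtrsim\delta^{-2}$.
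\end{enumerate}
\end{theorem}

Let us say what is not proved. We expect Theorem \ref{thm1} to hold down to $\delta=N^{-1+\xi}$ when $M=N$, but our comparison argument does not reach this scale. We do not know whether any power of $L$ is necessary. The proofs give the existence of $E$ and not an algorithm. Finally, Davies measured conditioning by $\|V\|\|V^{-1}\|$, where $V$ is an eigenvector matrix. For this quantity Corollary \ref{cor} gives the lower bound $c\delta^{-1/2}$, but we obtain a matching upper bound, up to logarithms, only for the normalised Frobenius version $N^{-1}\|V\|_2\|V^{-1}\|_2$.

The paper is organised as follows. In Section \ref{sec:var} we maximise $\int\log|\det(B-z)|\dd\mu(z)-\|B-A\|_2^2$ over $B$. The second order condition bounds $O$ by the reciprocal of the density of $\mu$, and comparison with rank one perturbations of finite size bounds $B-A$ in operator norm. Maximising a product in order to stay away from its zeros is an idea familiar from plank problems; see Ortega-Moreno's proof \cite{OM} of Ball's theorem \cite{B}, and \cite{GKP}. Theorem \ref{thm2} follows in Section \ref{sec:thm2}, with a density of order $\delta^2$. In Section \ref{sec:thm1} we show that the much larger density $\delta/(L^6\varrho_\delta)$ is allowed if the small singular subspaces of $X-z$ obey two operator norm bounds. One of them is an operator norm analogue of the singular vector overlap bounds in \cite{CEHS} and \cite[Theorem 1.3]{O}, and it gives \eqref{eq:lower} just as the bound in \cite{CEHS} does for $E=0$. In Section \ref{sec:sv} we prove both bounds for Voiculescu's model \cite{VDN} of the circular operator, by means of an algebraic identity, and transfer them to $X$ with the matrix concentration inequalities of \cite{BBH,BH}.

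\section{Maximisers of the Logarithmic Potential}\label{sec:var}
Let $A$ be any $N\times N$ matrix, let $\omega\geq0$ be a smooth function of compact support on $\mbb C$, and put $\mathrm d\mu=\omega\dd^2z$. Define
\begin{align}
\mc F(B):=\int\log|\det(B-z)|\dd\mu(z)-\|B-A\|_2^2.\label{eq:F}
\end{align}
The integral equals $\sum_n\phi(z_n)$, where $\phi(\lambda)=\int\log|\lambda-z|\dd\mu(z)$ is smooth, grows logarithmically and satisfies $\Delta\phi=2\pi\omega$. Hence $\mc F$ is continuous and attains its maximum.

\begin{definition}
A matrix $B$ is \textbf{$\mu$-regular} if for all unit vectors $\mbf x,\mbf y$ and all $\lambda>0$,
\begin{align}
\mu\left\{z:|\mbf y^*(B-z)^{-1}\mbf x|>\lambda\right\}\leq e^2/\lambda^2.\label{eq:weak}
\end{align}
\end{definition}

Integrating $\min\{\mu(U),e^2/\lambda^2\}$ over $\lambda$, we see that a $\mu$-regular matrix satisfies
\begin{align}
\int_U|\mbf y^*(B-z)^{-1}\mbf x|\dd\mu(z)\leq2e\,\mu(U)^{1/2}\|\mbf x\|\|\mbf y\|\label{eq:L1}
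\end{align}
for every Borel set $U$ and all vectors $\mbf x,\mbf y$.

\begin{proposition}\label{prop:var}
\begin{enumerate}[i)]
\item Every maximiser $B_0$ of $\mc F$ is $\mu$-regular and satisfies
\begin{align}
\|B_0-A\|\leq\frac12\sup_{\|\mbf x\|=\|\mbf y\|=1}\int|\mbf y^*(B_0-z)^{-1}\mbf x|\dd\mu(z)\leq e\,\mu(\mbb C)^{1/2}.\label{eq:force}
\end{align}
\item Some maximiser is a limit of $\mu$-regular matrices with distinct eigenvalues such that
\begin{align}
\left\|\left(\omega(z_n)^{1/2}O_{nm}\,\omega(z_m)^{1/2}\right)_{n,m=1}^N\right\|\leq\frac2\pi.\label{eq:levi}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\disc B$ be the discriminant of the characteristic polynomial. Put $\mc F_0=\mc F$ and $\mc F_\gamma=\mc F+\gamma\log|\disc|$ for $0<\gamma\leq1$. These functions are upper semicontinuous and tend to $-\infty$ at infinity, uniformly in $\gamma$. Let $B_\gamma$ be a maximiser of $\mc F_\gamma$. If $\gamma>0$, it has distinct eigenvalues. The inequality $\mc F_\gamma(B_\gamma)\geq\mc F_\gamma(B')$, applied to the dense set of $B'$ with $\disc B'\neq0$, shows that the $B_\gamma$ are bounded and that their limit points as $\gamma\downarrow0$ maximise $\mc F$.

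Fix $\gamma\geq0$ and unit vectors $\mbf x,\mbf y$, and set
\begin{align*}
f(z):=\mbf y^*(B_\gamma-z)^{-1}\mbf x,\qquad g:=\mbf y^*(B_\gamma-A)^*\mbf x.
\end{align*}
Comparing $B_\gamma$ with $B_\gamma+\zeta\mbf x\mbf y^*$ gives, for every $\zeta\in\mbb C$,
\begin{align}
\int\log|1+\zeta f|\dd\mu+\gamma\log\left|\frac{\disc(B_\gamma+\zeta\mbf x\mbf y^*)}{\disc B_\gamma}\right|\leq2\Re(\zeta g)+|\zeta|^2,\label{eq:test}
\end{align}
where the second term is omitted if $\gamma=0$. We average over $\zeta=se^{i\theta}$. The second term is subharmonic in $\zeta$ and vanishes at $0$, so its average is non-negative. Jensen's formula then gives
\begin{align*}
\int\log_+(s|f|)\dd\mu\leq s^2.
\end{align*}
The choice $s=e/\lambda$ proves that $B_\gamma$ is $\mu$-regular.

Now take $\gamma=0$ and let $\psi(\theta)$ be the right side of \eqref{eq:test} minus the left side. This function is non-negative and has mean at most $s^2$, so its first Fourier coefficient has modulus at most $s^2$. The first Fourier coefficient of $\log|1+ae^{i\theta}|$ has modulus $\frac12\min\{|a|,|a|^{-1}\}$. Therefore
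\begin{align*}
s|g|\leq s^2+\frac s2\int|f|\dd\mu.
\end{align*}
Dividing by $s$, letting $s\downarrow0$ and using \eqref{eq:L1}, we obtain \eqref{eq:force}.

Finally take $\gamma>0$ and any matrix $Y$. For small $\zeta$, the eigenvalues of $B_\gamma+\zeta Y$ are holomorphic in $\zeta$, and $\log|\disc(B_\gamma+\zeta Y)|$ is harmonic. The Laplacian of $\zeta\mapsto\mc F_\gamma(B_\gamma+\zeta Y)$ at its maximum $\zeta=0$ is non-positive, that is,
\begin{align*}
2\pi\sum_n\omega(z_n)|\mbf l_n^*Y\mbf r_n|^2\leq4\|Y\|_2^2.
\end{align*}
Thus the map $J:Y\mapsto(\omega(z_n)^{1/2}\mbf l_n^*Y\mbf r_n)_n$ has $\|J\|^2\leq2/\pi$. The matrix in \eqref{eq:levi} is $JJ^*$.
\end{proof}

Regularity also gives a pointwise bound on the resolvent.

\begin{lemma}\label{lem:res}
Suppose that $B$ is $\mu$-regular, $\|B\|\leq4$, and $\omega\geq\omega_0$ on $D(0,6)$, where $0<\omega_0\leq1$. Then $\|(B-z)^{-1}\|\lesssim\omega_0^{-1/2}/\dist(z,\spec B)$ for all $z\notin\spec B$.
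\end{lemma}

\begin{proof}
Write $d=\dist(z,\spec B)$. If $|z|>5$, then $\|(B-z)^{-1}\|\leq1/(|z|-4)\leq9/d$. Otherwise let $r=\min\{d,1\}\geq d/9$ and $U=D(z,r)$. Property \eqref{eq:weak} passes to smaller measures, so \eqref{eq:L1} holds for $\omega_0$ times Lebesgue measure on $U$. For unit vectors $\mbf x,\mbf y$, the function $f(w)=\mbf y^*(B-w)^{-1}\mbf x$ is holomorphic on $U$, and hence
\begin{align*}
|f(z)|\leq\frac1{\pi r^2}\int_U|f(w)|\dd^2w\leq\frac{2e}{r\sqrt{\pi\omega_0}}.&\qedhere
\end{align*}
\end{proof}

From now on $\chi:\mbb C\to[0,1]$ is a fixed smooth function equal to $1$ on $D(0,6)$ and supported in $D(0,13/2)$.

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}
For part i), take $\omega=c\delta^2\chi$ with $c$ so small that $e\mu(\mbb C)^{1/2}\leq\delta/2$. By Proposition \ref{prop:var} there is a $\mu$-regular $B$ with distinct eigenvalues that satisfies $\|B-A\|\leq\delta$ and \eqref{eq:levi}. Since $\|B\|\leq2$, we have $\omega(z_n)=c\delta^2$ for all $n$, so $\|O\|\lesssim\delta^{-2}$. The resolvent bound follows from Lemma \ref{lem:res}.

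For part ii), choose an integer $m\geq1$ such that $\beta=2^{-m}$ lies in $[220\delta,440\delta]$. Let $J$ be the weighted cyclic shift on $\mbb C^m$ with $J\mbf e_j=\mbf e_{j+1}$ for $j<m$ and $J\mbf e_m=\beta\mbf e_1$. Put
\begin{align*}
A:=\begin{pmatrix}0&0\\\mbf e_1/2&J\end{pmatrix}\oplus1_{N-m-1}.
\end{align*}
Then $AA^*\leq1$. Since $J^m=\beta$, for $|z|\leq1/4$ we have
\begin{align*}
\|(J-z)^{-1}\|=\frac{\|J^{m-1}+zJ^{m-2}+\cdots+z^{m-1}\|}{|\beta-z^m|}\leq\frac3\beta.
\end{align*}
It follows that $\|(A-z)^{-1}\|\leq4+6/\beta+3/\beta\leq11/\beta$ on the circle $|z|=1/4$. The only eigenvalue inside this circle is $0$. It is simple, with right eigenvector $(1,-\mbf e_m/(2\beta),0)$ and left eigenvector $(1,0,0)$, so its spectral projection has norm at least $1/(2\beta)$.

If $\|B-A\|\leq\delta\leq\beta/220$, the Neumann series shows that the resolvents of $A$ and $B$ differ by at most $11/(19\beta)$ on the circle. The same holds along the segment from $A$ to $B$. The Riesz projection of $B$ for this circle therefore has rank one, and its norm is at least $1/(4\beta)\gtrsim1/\delta$.\qed

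\section{Proof of Theorem \ref{thm1} for Matrices in $\mc E(\delta)$}\label{sec:thm1}
In this section $X$ is deterministic. Let $\mc D$ be the closure of $D(0,7)$. For $z\in\mc D$ and $0<t\leq1$, define
\begin{align*}
K_z(t):=t^2(|X_z|^2+t^2)^{-1},\qquad\wt K_z(t):=t^2(|X_z^*|^2+t^2)^{-1}.
\end{align*}
These are smoothed projections onto the right and left singular vectors of $X_z$ with singular values below $t$. They are increasing in $t$. We also define a length scale and a finite measure by
\begin{align*}
\ell_t(z):=\sqrt{t\varrho_t(z)},\qquad\mathrm d\nu(z):=\frac{1_{\mc D}(z)\dd^2z}{|1-|z|^2|^{1/2}}.
\end{align*}
We will often use the inequalities $t\leq\varrho_t^3$, $t^{2/3}\leq\ell_t\leq\varrho_t^2$ and $\varrho_t\lesssim1$ on $\mc D$.

\begin{definition}\label{def:E}
We write $X\in\mc E(\delta)$ if, for all $t\in[\delta,1]$ and $z\in\mc D$,
\begin{gather}
\|X\|\leq3;\tag{A1}\label{A1}\\
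\|\wt K_z(t)^{1/2}K_z(t)^{1/2}\|^2\lesssim t/\varrho_t(z);\tag{A2}\label{A2}\\
\left\|\int\big(K_w(t)+\wt K_w(t)\big)\dd\nu(w)\right\|\lesssim tL.\tag{A3}\label{A3}
\end{gather}
The implicit constants are the absolute constants obtained in Section \ref{sec:sv}.
\end{definition}

The following elementary facts are proved in Appendix \ref{sec:geometry}.

\begin{lemma}\label{lem:geom}
Let $z,w\in\mc D$ and $\delta\leq t\leq1$. If $|z-w|\leq\max\{\ell_t(z),\ell_t(w)\}$, then $\varrho_t(z)\simeq\varrho_t(w)$. Moreover, for any absolute constant $C$,
\begin{align}
\nu\big(D(z,C\ell_t(z))\big)\lesssim t,\qquad\int_{|w-z|>\ell_t(z)}\frac{\ell_t(z)^2+\ell_t(w)^2}{|z-w|^2}\dd\nu(w)\lesssim tL.\label{eq:geom}
\end{align}
\end{lemma}

\begin{proposition}\label{prop:det}
Both statements of Theorem \ref{thm1} hold for every $X\in\mc E(\delta)$.
\end{proposition}

For the proof we apply Section \ref{sec:var} with $A=X$ and
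\begin{align}
\omega(z):=\frac{\kappa\delta\,\chi(z)}{\varrho_\delta(z)},\qquad\kappa:=c_0L^{-6},\label{eq:omega}
\end{align}
where $c_0$ is a small absolute constant. Note that $\mu\leq\kappa\delta\nu$. The last bound in \eqref{eq:force} only gives $\|B_0-X\|\lesssim\sqrt{\kappa\delta}$, and the main point is to improve it.

\begin{lemma}\label{lem:boot}
If $X\in\mc E(\delta)$ and $c_0$ is small enough, then every maximiser $B_0$ of $\mc F$ satisfies $\|B_0-X\|\leq\delta/2$.
\end{lemma}

\begin{proof}
Put $E=B_0-X$ and $s=\max\{\|E\|,\delta\}$. By \eqref{eq:force}, $s\leq1$ if $c_0$ is small. Introduce the $2N\times2N$ matrices
\begin{align*}
W_z:=\begin{pmatrix}0&X_z\\X_z^*&0\end{pmatrix},\quad F:=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad G_z:=(W_z-is)^{-1},\quad\Lambda_z:=(W_z^2+s^2)^{-1/4}.
\end{align*}
Then $\|\Lambda_z\|\leq s^{-1/2}$, and $G_z=\Lambda_zU_z\Lambda_z$ with $U_z$ unitary.

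We first restate the hypotheses in terms of $\Lambda_z$. Let $\mc T=\{s,2s,4s,\dots\}\cap(0,1]$, so that $|\mc T|\lesssim L$. For each $x\in[0,10]$ there is a $t\in\mc T$ with $t\simeq x+s$. By \eqref{A1} this gives
\begin{align}
\Lambda_z^2\leq C\sum_{t\in\mc T}\frac1t\begin{pmatrix}\wt K_z(t)&0\\0&K_z(t)\end{pmatrix},\qquad z\in\mc D.\label{eq:dyadic}
\end{align}
Together with \eqref{A3}, this implies
\begin{align}
\left\|\int\Lambda_w^2\dd\nu(w)\right\|\lesssim L^2.\label{eq:bessel}
\end{align}
Applying \eqref{eq:dyadic} to each of the two factors $\Lambda_z$, and then \eqref{A2} at the scale $\max\{t,t'\}$, we also find
\begin{align}
\|\Lambda_zF\Lambda_z\|^2\lesssim\sum_{t,t'\in\mc T}\frac{\|\wt K_z(t')^{1/2}K_z(t)^{1/2}\|^2}{tt'}\lesssim\sum_{t,t'\in\mc T}\frac1{\min\{t,t'\}\varrho_s(z)}\lesssim\frac L{\ell_s(z)^2}.\label{eq:LFL}
\end{align}

Next we estimate the resolvent of $B_0$ on small discs. For $w\in\mc D$ let
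\begin{align*}
h(w):=cL^{-1/2}\ell_s(w),\qquad D_w:=D(w,h(w)),
\end{align*}
with $c\leq1$ so small that $h(w)\|\Lambda_wF\Lambda_w\|\leq1/4$. For $z=w+\zeta\in D_w$ we have $W_z=W_w-\zeta F-\bar\zeta F^*$. The Neumann series therefore takes the form
\begin{align}
G_z=\sum_{j,k\geq0}\zeta^j\bar\zeta^k\Lambda_wM_{jk}\Lambda_w,\qquad\sum_{j,k\geq0}h(w)^{j+k}\|M_{jk}\|\leq2,\label{eq:taylor}
\end{align}
where the matrices $M_{jk}$ do not depend on $z$. Now set
\begin{align*}
V:=\begin{pmatrix}0&E\\E^*&0\end{pmatrix}+is,\qquad\mc R_z:=(G_z^{-1}+V)^{-1}=\begin{pmatrix}0&(B_0^*-\bar z)^{-1}\\(B_0-z)^{-1}&0\end{pmatrix}.
\end{align*}
We have $\|V\|\leq2s$ and, for $z\notin\spec B_0$,
\begin{align*}
\mc R_z=G_z-G_zVG_z+G_zV\mc R_zVG_z.
\end{align*}
Let $\mbf x,\mbf y\in\mbb C^{2N}$ be unit vectors. Inserting \eqref{eq:taylor} and using $\|\Lambda_wV\Lambda_w\|\leq2$, we obtain on $D_w$
\begin{align*}
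|\mbf y^*\mc R_z\mbf x|\leq10\|\Lambda_w\mbf x\|\|\Lambda_w\mbf y\|+\sum_{j,k,j',k'}|\mbf y_{j'k'}^*\mc R_z\mbf x_{jk}|,
\end{align*}
where
\begin{align*}
\mbf x_{jk}:=h(w)^{j+k}V\Lambda_wM_{jk}\Lambda_w\mbf x,\qquad\mbf y_{jk}:=h(w)^{j+k}V^*\Lambda_wM_{jk}^*\Lambda_w\mbf y.
\end{align*}
These vectors do not depend on $z$, so \eqref{eq:L1} applies to both blocks of $\mc R_z$ in every term. They satisfy $\sum\|\mbf x_{jk}\|\leq4s^{1/2}\|\Lambda_w\mbf x\|$ and $\sum\|\mbf y_{jk}\|\leq4s^{1/2}\|\Lambda_w\mbf y\|$. Furthermore, $\mu(D_w)\lesssim\kappa\delta s\leq\kappa s^2$ by \eqref{eq:geom}. Hence
\begin{align}
\int_{D_w}|\mbf y^*\mc R_z\mbf x|\dd\mu(z)&\lesssim\left(\mu(D_w)+s\,\mu(D_w)^{1/2}\right)\|\Lambda_w\mbf x\|\|\Lambda_w\mbf y\|\nonumber\\
&\lesssim\kappa^{1/2}s^2\|\Lambda_w\mbf x\|\|\Lambda_w\mbf y\|.\label{eq:local}
\end{align}

It remains to sum over the discs. Let $z$ be in the support of $\mu$. By Lemma \ref{lem:geom}, if $|w-z|$ is at most a small constant times $h(z)$, then $w\in\mc D$, $h(w)\simeq h(z)$ and $z\in D_w$. Thus $\int_{\mc D}1_{D_w}(z)h(w)^{-2}\dd^2w\gtrsim1$. On the other hand, $h(w)^{-2}\dd^2w\lesssim(L/s)\dd\nu(w)$ on $\mc D$. Integrating \eqref{eq:local} against $h(w)^{-2}\dd^2w$ and using Cauchy--Schwarz and \eqref{eq:bessel}, we get
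\begin{align*}
\int|\mbf y^*\mc R_z\mbf x|\dd\mu(z)\lesssim\kappa^{1/2}sL\int\|\Lambda_w\mbf x\|\|\Lambda_w\mbf y\|\dd\nu(w)\lesssim\kappa^{1/2}L^3s=c_0^{1/2}s.
\end{align*}
For small $c_0$, the first inequality in \eqref{eq:force} now gives $\|E\|\leq s/2$. This forces $s=\delta$ and $\|E\|\leq\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $\|E\|\leq\delta$, and let $z$ be a simple eigenvalue of $X+E$ with unit right and left eigenvectors $\mbf u,\mbf v$. Then $|z|\leq4$ and $\|X_z\mbf u\|,\|X_z^*\mbf v\|\leq\delta$. Consequently $\|K_z(\delta)^{-1/2}\mbf u\|^2\leq2$ and $\|\wt K_z(\delta)^{-1/2}\mbf v\|^2\leq2$. By \eqref{A2} we have $|\mbf v^*\mbf u|^2\lesssim\delta/\varrho_\delta(z)$. The overlap of $z$ is $|\mbf v^*\mbf u|^{-2}$, so \eqref{eq:lower} follows.

By Lemma \ref{lem:boot} and Proposition \ref{prop:var}, there is a $\mu$-regular $B$ with distinct eigenvalues that satisfies $\|B-X\|\leq\delta$ and \eqref{eq:levi}. Since $\|B\|\leq4$, we have $\omega(z_n)=\kappa\delta/\varrho_\delta(z_n)$, which gives \eqref{eq:upper}. Since $\omega\gtrsim\kappa\delta$ on $D(0,6)$, Lemma \ref{lem:res} gives \eqref{eq:res}.
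\end{proof}

\section{Overlap of Singular Subspaces and Proof of Theorem \ref{thm1}}\label{sec:sv}
\subsection{The Circular Operator}
Let $S,T$ be isometries of a Hilbert space with $S^*T=0$. We call
\begin{align*}
\cc:=S+T^*
\end{align*}
a circular operator, and we write $Q:=1-SS^*-TT^*$, which is an orthogonal projection. Inner products are antilinear in the first argument. In this subsection we prove \eqref{A2} and \eqref{A3} with $\cc$ in place of $X$. We fix $t\in[\delta,1]$ and drop it from the notation for $K_z$, $\wt K_z$, $\varrho$ and $\ell$.

To a point $z\in\mc D$ and a vector $u$ we associate
\begin{align*}
f:=(\cc-z)u,\qquad a:=(S-z)u,\qquad b:=(S^*-\bar z)u,
\end{align*}
so that $T^*u=f-a$ and $\|K_z^{-1/2}u\|^2=\|u\|^2+t^{-2}\|f\|^2$. Primes denote the corresponding objects for a second pair $(z',u')$.

\begin{lemma}\label{lem:id}
With $\zeta=z-z'$, we have
\begin{align}
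|\zeta|^2\ip u{u'}=\zeta\ip u{b'}-\bar\zeta\ip b{u'}+\ip b{b'}+\ip{Qu}{Qu'}+\ip f{f'}-\ip f{a'}-\ip a{f'}.\label{eq:id}
\end{align}
If $\|K_z^{-1/2}u\|\leq1$, then
\begin{align}
\|f\|\leq t,\qquad\|a\|+\|T^*u\|\lesssim\varrho(z),\qquad\|b\|+\|Qu\|\lesssim\ell(z).\label{eq:apriori}
\end{align}
\end{lemma}

\begin{proof}
Since $S$ is an isometry,
\begin{align}
\ip a{a'}=\ip u{u'}+\bar zz'\ip u{u'}-z'\ip u{S^*u'}-\bar z\ip{S^*u}{u'}.\label{eq:aa}
\end{align}
Inserting $1=SS^*+TT^*+Q$ in the first term on the right, we obtain
\begin{align*}
\ip a{a'}-\ip{T^*u}{T^*u'}-\ip{Qu}{Qu'}=\ip{S^*u-\bar z'u}{S^*u'-\bar zu'}=\ip{b+\bar\zeta u}{b'-\bar\zeta u'}.
\end{align*}
Expanding and using $T^*u=f-a$ and $T^*u'=f'-a'$ gives \eqref{eq:id}.

Now assume $\|K_z^{-1/2}u\|\leq1$, so that $\|u\|\leq1$ and $\|f\|\leq t$. Taking $(z',u')=(z,u)$ in \eqref{eq:id} gives
\begin{align}
\|b\|^2+\|Qu\|^2\leq2t\|a\|.\label{eq:bQ}
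\end{align}
The same choice in \eqref{eq:aa}, together with $t\leq\varrho^3$, gives
\begin{align*}
\|a\|^2=(1-|z|^2)\|u\|^2-2\Re\big(z\ip ub\big)\lesssim\varrho^2+\varrho^{3/2}\|a\|^{1/2}.
\end{align*}
Thus $\|a\|\lesssim\varrho$. The other bounds follow from \eqref{eq:bQ} and $\|T^*u\|\leq t+\|a\|$.
\end{proof}

\begin{lemma}\label{lem:A2}
A circular operator satisfies \eqref{A2}.
\end{lemma}

\begin{proof}
Let $\|K_z^{-1/2}u\|\leq1$ and $\|\wt K_z^{-1/2}v\|\leq1$. We must show that $|\ip vu|\lesssim\sqrt{t/\varrho}$. Lemma \ref{lem:id}, applied to the circular operator $\cc^*=T+S^*$ at the point $\bar z$, gives
\begin{align*}
\|S^*v\|\lesssim\varrho,\qquad\|(T^*-z)v\|+\|Qv\|\lesssim\ell.
\end{align*}
We use the decomposition
\begin{align*}
\ip vu=\ip{S^*v}{S^*u}+\ip{T^*v}{T^*u}+\ip{Qv}{Qu}
\end{align*}
in two ways. Bounding each term directly gives $|\ip vu|\lesssim\varrho$, and hence
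\begin{align*}
t^{2/3}|\ip vu|\lesssim t^{1/2}\varrho^{3/2}.
\end{align*}
Alternatively, we replace $S^*u$ by $\bar zu$ and $T^*v$ by $zv$. Since $\ell^2+t\lesssim\ell\varrho$, this gives
\begin{align*}
\ip vu=\bar z\ip v{(S+T^*)u}+O(\ell\varrho)=|z|^2\ip vu+O(\ell\varrho),
\end{align*}
and hence $|1-|z|^2|\,|\ip vu|\lesssim t^{1/2}\varrho^{3/2}$. Adding the two estimates, we conclude that $\varrho^2|\ip vu|\lesssim t^{1/2}\varrho^{3/2}$.
\end{proof}

\begin{lemma}\label{lem:A3}
A circular operator satisfies \eqref{A3}.
\end{lemma}

\begin{proof}
By passing to $\cc^*$, it suffices to bound $\beta:=\|\int K_z\dd\nu(z)\|$. This is the squared norm of the map $\xi\mapsto\int K_z^{1/2}\xi_z\dd\nu(z)$ on vector-valued $L^2(\nu)$. In other words, $\beta$ is the best constant in
\begin{align}
\left\|\int u_z\dd\nu(z)\right\|^2\leq\beta\int n(z)^2\dd\nu(z),\qquad n(z):=\|K_z^{-1/2}u_z\|.\label{eq:beta}
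\end{align}
Take a family with $\int n^2\dd\nu=1$, and write the left side as $\iint\ip{u_z}{u_w}\dd\nu(z)\dd\nu(w)$. Let $\mc P$ be the symmetric set of pairs with $|z-w|>\max\{\ell(z),\ell(w)\}$.

Off $\mc P$ we use $|\ip{u_z}{u_w}|\leq n(z)n(w)$. By Lemma \ref{lem:geom} and Schur's test, these pairs contribute $O(t)$. On $\mc P$, Lemma \ref{lem:id} gives
\begin{align*}
\ip{u_z}{u_w}=\frac{\ip{u_z}{b_w}}{\bar z-\bar w}+\frac{\ip{b_z}{u_w}}{w-z}+O\left(\frac{\ell(z)^2+\ell(w)^2}{|z-w|^2}\,n(z)n(w)\right),
\end{align*}
where $b_z=(S^*-\bar z)u_z$. The error term contributes $O(tL)$, by \eqref{eq:geom} and Schur's test. The integrals of the first two terms are complex conjugates of each other. To bound the first, we apply \eqref{eq:beta} for each fixed $w$ to the family $1_{\mc P}(z,w)u_z/(z-w)$, and we use $\|b_w\|\lesssim\ell(w)n(w)$:
\begin{align*}
\left|\iint_{\mc P}\frac{\ip{u_z}{b_w}}{\bar z-\bar w}\dd\nu(z)\dd\nu(w)\right|&\lesssim\beta^{1/2}\int\left(\int\frac{1_{\mc P}(z,w)n(z)^2}{|z-w|^2}\dd\nu(z)\right)^{1/2}\ell(w)n(w)\dd\nu(w)\\
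&\leq\beta^{1/2}\left(\iint_{\mc P}\frac{n(z)^2\ell(w)^2}{|z-w|^2}\dd\nu(z)\dd\nu(w)\right)^{1/2}\lesssim(\beta tL)^{1/2}.
\end{align*}
Taking the supremum over families gives $\beta\lesssim tL+(\beta tL)^{1/2}$. Since $\beta\leq\nu(\mbb C)$ is finite, $\beta\lesssim tL$.
\end{proof}

\subsection{Comparison with Finite Matrices}
We use the following combination of the spectrum universality theorem of Brailovskaya--van Handel \cite[Theorem 2.6]{BH} with the Gaussian bound of Bandeira--Boedihardjo--van Handel \cite[Theorem 1.2]{BBH}. Let $Z=Z_0+\sum_iZ_i$ be an $n\times n$ Hermitian matrix, where $Z_0$ is deterministic and the $Z_i$ are independent, centred and Hermitian with $\|Z_i\|\leq R$ almost surely. Put
\begin{align*}
\sigma^2:=\|\mbb E(Z-Z_0)^2\|,\qquad v^2:=\sup_{\|P\|_2=1}\mbb E|\tr(Z-Z_0)P|^2.
\end{align*}
Write the Gaussian matrix with the same mean and covariance as $Z_0+\sum_ig_iH_i$, with independent standard real Gaussians $g_i$. Let $Z_{\rm free}=Z_0\otimes1+\sum_iH_i\otimes(\lambda_i+\lambda_i^*)$, where the $\lambda_i$ are the creation operators on the full Fock space, so that $\lambda_i^*\lambda_j=\delta_{ij}$. Then for $u\geq1$, with probability at least $1-2ne^{-u}$, every eigenvalue of $Z$ is within
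\begin{align}
C\left((v\sigma)^{1/2}(\log n)^{3/4}+vu^{1/2}+R^{1/3}\sigma^{2/3}u^{2/3}+Ru\right)\label{eq:BH}
\end{align}
of $\spec Z_{\rm free}$.

\begin{lemma}\label{lem:transfer}
Let $X$ be as in Definition \ref{def:X}. Let $d\leq M^{1/2}$, and let $a_0,a_1,a_2$ and $q=q^*$ be deterministic $d\times d$ matrices of norm $O(1)$. Put $Y(x):=a_0\otimes1+a_1\otimes x+a_2\otimes x^*$. If $|Y(\cc)|^2+q\otimes1\geq0$ for every circular operator $\cc$, then with very high probability
\begin{align*}
|Y(X)|^2+q\otimes1\geq-M^{-1/14}.
\end{align*}
Moreover, $\|X\|\leq3$ with very high probability.
\end{lemma}

\begin{proof}
Let $\wh X$ be obtained from $X$ by setting the entries of modulus greater than $M^{-1/4}$ to zero and then subtracting the mean. By the moment assumption and $M\geq N^\epsilon$, we have $\|X-\wh X\|\leq M^{-1}$ with very high probability, and, in operator norm,
\begin{align}
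\mbb E\wh X^*\wh X=1+o(M^{-1/2}),\qquad\mbb E\wh X\wh X^*=1+o(M^{-1/2}),\qquad\mbb E\wh X^2=o(M^{-1/2}).\label{eq:cov}
\end{align}
Here all three expectations are diagonal, and the last has entries $\mbb E\wh x_{jj}^2$.

Expand $\wh X=\sum_i\xi_iA_i$, where the $\xi_i$ are orthonormal real random variables and the $A_i$ are deterministic. The free model of $\wh X$ is $S_0+T_0^*$, where
\begin{align*}
S_0:=\sum_iA_i\otimes\lambda_i,\qquad T_0:=\sum_iA_i^*\otimes\lambda_i.
\end{align*}
The operators $S_0^*S_0$, $T_0^*T_0$ and $T_0^*S_0$ are the three matrices in \eqref{eq:cov}, tensored with $1$. By polar decomposition, the row $(S_0\ \ T_0)$ is within $o(M^{-1/2})$ of an isometry $(S\ \ T)$. Hence the free model is within $o(M^{-1/2})$ of a circular operator $\cc$.

Consider a Hermitian pencil $Z(x)=\alpha_0\otimes1+\alpha\otimes x+\alpha^*\otimes x^*$ with coefficients of size at most $3d$ and $\|\alpha\|\lesssim1$. For $Z(\wh X)$ we have $\sigma\lesssim1$, $R\lesssim M^{-1/4}$ and $v^2\lesssim C_2\|\alpha\|_2^2/M\lesssim C_2M^{-1/2}$. By \eqref{eq:BH} with $u=\log^2N$, with very high probability,
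\begin{align}
\spec Z(X)\subset\spec Z(\cc)+[-M^{-1/13},M^{-1/13}].\label{eq:incl}
\end{align}
Taking for $Z(x)$ the Hermitisation of $x$ and using $\|\cc\|\leq2$, we get $\|X\|\leq3$.

Now let $m=\|q\|+1$ and take for $Z(x)$ the Hermitisation of the rectangular pencil
\begin{align*}
\wt Y(x):=\begin{pmatrix}Y(x)\\(q+m)^{1/2}\otimes1\end{pmatrix},\qquad|\wt Y(x)|^2=|Y(x)|^2+q\otimes1+m.
\end{align*}
By hypothesis $|\wt Y(\cc)|^2\geq m$, so $0$ is the only possible point of $\spec Z(\cc)$ in $(-\sqrt m,\sqrt m)$. The singular values of $\wt Y(X)$ are eigenvalues of $Z(X)$, and they are at least $1$ because $q+m\geq1$. By \eqref{eq:incl} they are therefore at least $\sqrt m-M^{-1/13}$. Squaring completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop:det}, it suffices to show that $X\in\mc E(\delta)$ with very high probability. Condition \eqref{A1} is part of Lemma \ref{lem:transfer}.

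For any operator in place of $X$, we have $K_z(t)\leq K_z(t')\leq4K_z(t)$ if $t\leq t'\leq2t$, and $K_z(t)\leq3K_w(t)$ if $|z-w|\leq t$. The same holds for $\wt K$. We may therefore restrict $t$ to $O(L)$ dyadic values. For each such $t$ we partition $\mc D$ into $d\lesssim t^{-2}$ sets of diameter at most $t$, with masses $\nu_j$ and representatives $w_j$. It is enough to prove \eqref{A2} at the points $w_j$, and \eqref{A3} with the integral replaced by the corresponding sum. This leaves $O(\delta^{-2})$ statements. Note that $d\leq M^{1/2}$ for large $N$, and that $M^{-1/14}\leq t^2$.

By Lemma \ref{lem:A2}, with $\gamma=C\sqrt{t/\varrho_t(z)}$, every circular operator satisfies
\begin{align*}
\|\cc_zu\|^2+\|\cc_z^*v\|^2+t^2(\|u\|^2+\|v\|^2)-\frac{2t^2}\gamma\Re\ip vu\geq0
\end{align*}
for all $u,v$. By Lemma \ref{lem:A3}, it satisfies $\sum_j\nu_jK_{w_j}(t)\leq\beta$ with $\beta=CtL$. Equivalently, for all $u_1,\dots,u_d$,
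\begin{align*}
\sum_j\|\cc_{w_j}u_j\|^2+t^2\sum_j\|u_j\|^2-\frac{t^2}\beta\Big\|\sum_j\nu_j^{1/2}u_j\Big\|^2\geq0,
\end{align*}
and the same holds with $\cc_{w_j}^*$ in place of $\cc_{w_j}$. Each of these inequalities has the form $|Y(\cc)|^2+q\otimes1\geq0$ with coefficients of norm $O(1)$. Lemma \ref{lem:transfer} and a union bound show that, with very high probability, they all hold for $X$ once the coefficient $t^2$ of the squared norms $\|u\|^2$, $\|v\|^2$, $\|u_j\|^2$ is doubled. This gives \eqref{A2} and \eqref{A3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bound follows from \eqref{eq:upper}. For the lower bound we show that a positive fraction of the eigenvalues stays in the bulk. By the usual moment method, the empirical distribution of the singular values $s_n(X)$ converges in probability to the quarter-circle law, under which $\log x$ has mean $-1/2$. Hence there is an absolute constant $a\in(0,1)$ such that, with probability tending to one,
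\begin{align*}
\frac1N\sum_n\log(s_n(X)+a)\leq-\frac13.
\end{align*}
If $\|E\|\leq\delta\leq a$, Weyl's majorant theorem gives
\begin{align*}
\sum_n\log\max\{|z_n|,a\}\leq\sum_n\log\max\{s_n(X+E),a\}\leq-\frac N3.
\end{align*}
At least $N/(6|\log a|)$ eigenvalues therefore satisfy $|z_n|\leq e^{-1/6}$. Each of them has $O_{nn}\gtrsim1/\delta$ by \eqref{eq:lower}. If $\delta>a$, the lower bound follows from $O_{nn}\geq1$.
\end{proof}

\appendix
\section{Estimates on the Measure $\nu$: Proof of Lemma \ref{lem:geom}}\label{sec:geometry}
We drop the subscript $t$. By \eqref{eq:rho}, for $z,w\in\mc D$ we have
\begin{align}
|\varrho(z)^2-\varrho(w)^2|\leq14|z-w|.\label{eq:lip}
\end{align}
Suppose that $|z-w|\leq\ell(w)$. Since $\ell(w)\leq\varrho(w)^2$, we get $\varrho(z)\lesssim\varrho(w)$. Since $t\leq\varrho(z)^3$, we also get $\varrho(w)^2\leq\varrho(z)^2+14\varrho(z)^{3/2}\varrho(w)^{1/2}$, so that $\varrho(w)\lesssim\varrho(z)$. By symmetry this proves the first claim.

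Next, for $z\in\mc D$ and $0<r\lesssim1$,
\begin{align*}
\nu(D(z,r))\lesssim\frac{r^2}{(|1-|z|^2|+r)^{1/2}}.
\end{align*}
This is trivial for $r\gtrsim1$. If $28r\leq|1-|z|^2|$, then the density of $\nu$ on the disc is $O(|1-|z|^2|^{-1/2})$. In the remaining case, the disc lies in an annular sector of width $O(r)$ and angle $O(r)$ around the unit circle, and this sector has mass $O(r^{3/2})$.

If $r\geq\ell(z)$, then $r\geq t^{2/3}$, and the last bound becomes
\begin{align*}
\nu(D(z,r))\lesssim\frac{r^2}{\varrho(z)+r^{1/2}}.
\end{align*}
Taking $r=C\ell(z)$ gives the first estimate in \eqref{eq:geom}. On the annulus $r/2<|w-z|\leq r$, the integrand in the second estimate is $O(t(\varrho(z)+r^{1/2})/r^2)$ by \eqref{eq:lip}. Each dyadic annulus therefore contributes $O(t)$, and there are $O(L)$ of them.\qed

\begin{thebibliography}{99}
\bibitem{B} K. Ball, The complex plank problem, \emph{Bull. London Math. Soc.} 33 (2001).
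\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel, Matrix concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023).
\bibitem{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava, Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time, \emph{Found. Comput. Math.} 23 (2023).
\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee and N. Srivastava, Gaussian regularization of the pseudospectrum and Davies' conjecture, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BD} P. Bourgade and G. Dubach, The distribution of overlaps between eigenvectors of Ginibre matrices, \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{BH} T. Brailovskaya and R. van Handel, Universality and sharp matrix concentration inequalities, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{CM} J. T. Chalker and B. Mehlig, Eigenvector statistics in non-Hermitian random matrix ensembles, \emph{Phys. Rev. Lett.} 81 (1998).
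\bibitem{CEHS} G. Cipolloni, L. Erd\H os, J. Henheik and D. Schr\"oder, Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices, \emph{J. Funct. Anal.} 287 (2024).
\bibitem{C} M. J. Colbrook, Deterministic regularisation of the nonsymmetric eigenproblem, arXiv:2611.28614.
\bibitem{D} E. B. Davies, Approximate diagonalization, \emph{SIAM J. Matrix Anal. Appl.} 29 (2008).
\bibitem{EJ} L. Erd\H os and H. C. Ji, Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{F} Y. V. Fyodorov, On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry, \emph{Comm. Math. Phys.} 363 (2018).
\bibitem{GKP} A. Glazyrin, R. Karasev and A. Polyanskii, Covering by planks and avoiding zeros of polynomial mappings, \emph{Int. Math. Res. Not.} (2023).
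\bibitem{JSS} V. Jain, A. Sah and M. Sawhney, On the real Davies' conjecture, \emph{Ann. Probab.} 49 (2021).
\bibitem{OM} O. Ortega-Moreno, The complex plank problem, revisited, \emph{Discrete Comput. Geom.} 71 (2024).
\bibitem{O} M. Osman, Universality for diagonal eigenvector overlaps of non-Hermitian random matrices, arXiv:2409.16144.
\bibitem{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica, \emph{Free Random Variables}, American Mathematical Society, 1992.
\bibitem{R} The distribution of eigenvector overlaps for complex eigenvalues of real i.i.d.\ matrices, arXiv:2612.25050.
\end{thebibliography}

\end{document}
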